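\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\tr{\mathrm{tr}}
\def\Hess{\mathrm{Hess}\,}
\def\re{\mathrm{Re}\,}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Polynomial integrals of billiards and Clifford foliations]
{Polynomial integrals of convex billiards and Clifford foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first integrals, polynomial in the velocity, of billiards within smooth strictly convex hypersurfaces of $\R^n$. In the plane only ellipses have such integrals, and in higher dimensions the classical examples are ellipsoids and tables with a continuous symmetry. We show that this list is incomplete for every $n\ge16$: Clifford systems produce quartic tables with a finite isometry group and a quadratic integral. In dimensions $n=16^k$ they produce analytic tables with a finite isometry group and $2n-O(\log^2n)$ independent polynomial integrals, whose degrees cannot be bounded independently of $n$. Conversely, using complex light-like hypersurfaces, we prove that all polynomial integrals come from Riemannian foliations whenever the normal of the table is not an algebraic function of the point. For quadratic integrals of analytic tables, this holds whenever the table is not algebraic.
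\end{abstract}

\maketitle

\tableofcontents

\setlength{\parskip}{2pt}

\section{Introduction}
\label{sec:intro}
Conservation laws polynomial in the velocity are among the oldest objects of mechanics, and billiards form one of the few classes of systems where one may hope to find all of them. The subject is surveyed in \cite{BM18}. For smooth convex tables in the plane the answer is known. Bolotin \cite{Bol90} proved that a nontrivial polynomial integral forces the boundary to be algebraic, and the works of Bialy and Mironov \cite{BM17} and Glutsyuk \cite{Glu21} show that it is an ellipse. This is the polynomial version of the Birkhoff conjecture; a proof of the version with caustics was announced in \cite{Ope26}.

In dimension $n\ge3$ there are two classical sources of integrals. Billiards within ellipsoids have quadratic integrals \cite{MV91}, and tables invariant under a one-parameter group of isometries have linear ones, see \cite{DM22}. Mironov and Yin \cite{MY25,MY26} showed that billiards within cones are integrable too, but cones are unbounded and invariant under dilations. The counterpart of the planar theorem is therefore the following question:
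\begin{quote}
\emph{Must a bounded, smooth, strictly convex billiard table with a nontrivial polynomial integral be an ellipsoid or have a continuous symmetry?}
\end{quote}

We show that the answer is negative for all $n\ge16$. Our starting point is that a linear integral does not depend at all on the normal component of the velocity at the boundary. We call an integral of any degree with this property \emph{tangential}. A tangential integral gives rise to a Riemannian foliation, and the leaves of such a foliation need not be orbits of a group. We construct tangential integrals for the Clifford foliations, which Radeschi \cite{Rad14} introduced as an extension of the work of Ferus, Karcher and M\"unzner \cite{FKM81}. The simplest of the resulting tables is bounded by the quartic
$$
|x|^2+\varepsilon\sum_{i=0}^{8}\gamma_i\scal{P_ix}{x}^2=1,\qquad x\in\R^{16},
$$
where $P_0,\dots,P_8$ are anticommuting symmetric involutions.

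We also prove that, outside a thin class of tables, Riemannian foliations are the only source of polynomial integrals. This converse is not a full classification. It leaves out tables whose normal is somewhere an algebraic function of the point and, for quadratic integrals of analytic tables, the algebraic tables. We do not decide whether $16$ is the least dimension of a counterexample, and we make no claim that our tables are Liouville integrable.

In Section \ref{sec:integrals} we fix the terminology and attach a Riemannian foliation to a tangential integral, see Proposition \ref{prop:foliation}. Section \ref{sec:clifford} contains the construction: the quadratic integral is given in Theorem \ref{th:casimir}, and the question above is answered in Theorem \ref{th:quartic}. Section \ref{sec:converse} is devoted to the converse, in any dimension $n\ge3$. Its main tool is Proposition \ref{prop:key}, proved by following an integral along the generatrices of complex light-like hypersurfaces. From it we derive Theorem \ref{th:structure} for integrals of arbitrary degree, and Theorem \ref{th:quadratic}, a higher-dimensional form of Bolotin's algebraicity theorem for quadratic integrals. In Section \ref{sec:algebra} we count the integrals of Clifford tables in Theorem \ref{th:many}, and determine all of them for an explicit table in Theorem \ref{th:all}. As a consequence, Theorem \ref{th:degree} gives convex billiards with integrals that do not reduce to those of any prescribed degree.

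\section{Polynomial integrals of billiards}
\label{sec:integrals}
Section \ref{sec:basic} recalls the basic notions. In Section \ref{sec:tangential} we introduce tangential integrals and explain their geometric meaning.

\subsection{Billiards and Killing tensors}
\label{sec:basic}
A \emph{table} is a bounded convex domain $\Omega\subset\R^n$, $n\ge3$, whose boundary $S$ is of class $C^\infty$ and has definite second fundamental form. We denote the unit normal by $\nu$. A \emph{piece} of $S$ is a nonempty connected open subset. For functions of the position $x$ and the velocity $v$ we put
$$
\{f,g\}=\scal{f_v}{g_x}-\scal{f_x}{g_v},\qquad H=|v|^2 .
$$
The scalar product is extended to $\C^n$ bilinearly.

A \emph{Killing tensor} on a connected open subset of $\R^n$ is a smooth function $F(x,v)$, polynomial in $v$, with $\{F,H\}=0$. Its degree always means the degree in $v$. Its homogeneous components are Killing tensors as well. The following fact is classical.

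\begin{lemma}\label{lemma:killing}
A homogeneous Killing tensor of degree $m$ is a polynomial of degree at most $m$ in $x$.
\end{lemma}

\begin{proof}
For $x$, $y$ in a small ball we have $F(x,y-x)=F(y,y-x)$. This function is a polynomial of degree at most $m$ in $y$ for fixed $x$, and in $x$ for fixed $y$. Hence it is a polynomial of total degree at most $2m$, and so is $F$.
\end{proof}

A \emph{polynomial integral} of the billiard in $\Omega$ is a Killing tensor satisfying
$$
F\big(x,v-2\scal{v}{\nu(x)}\nu(x)\big)=F(x,v),\qquad x\in S,\ v\in\R^n.
$$
It is \emph{nontrivial} if it is not constant on $\{H=1\}$. Homogeneous integrals of degree one are the functions $\scal{\xi(x)}{v}$, where $\xi$ is a Killing vector field tangent to $S$. Thus nonzero ones exist exactly when the isometry group of $\Omega$ is infinite.

\subsection{Tangential integrals and Riemannian foliations}
\label{sec:tangential}

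\begin{definition}
A Killing tensor $G$ is a \emph{tangential integral} of $\Omega$ if
$$
G(x,v+t\nu(x))=G(x,v)\qquad\text{for all } x\in S,\ v\in\R^n,\ t\in\R.
$$
\end{definition}

Every polynomial in $H$ and tangential integrals is a polynomial integral.

Recall that a foliation is \emph{Riemannian} if its leaves are locally equidistant. Equivalently, $\scal{\nabla f}{\nabla g}$ is constant on the local leaves whenever $f$ and $g$ are.

\begin{proposition}\label{prop:foliation}
Let $G$ be a nonconstant tangential integral. Outside a proper algebraic subset of $\R^n$, the vector fields $x\mapsto G_v(x,v)$, $v\in\R^n$, and their iterated brackets span a Riemannian foliation with leaves of positive dimension. It is tangent to $S$ and to all outer parallel hypersurfaces of $S$.
\end{proposition}

\begin{proof}
The fields are polynomial and not all zero. Where the Lie algebra they generate has maximal rank, it defines a foliation. A function $f(x)$ is constant on the local leaves if and only if $\{G,f\}=0$. Since $\{G,H\}=0$ and $\{f,\{g,H\}\}=2\scal{\nabla f}{\nabla g}$, the Jacobi identity shows that the foliation is Riemannian. It is tangent to $S$ because $\scal{G_v}{\nu}=0$ on $S$.

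Let $\rho$ be the distance to $S$, considered outside $\Omega$. The map $(x,v)\mapsto(x,v+t\nabla\rho)$ is canonical. Hence $G(x,v+t\nabla\rho)=\sum_{j=0}^kt^jG_j$, where $G_k\not\equiv0$, commutes with $H+2t\scal{\nabla\rho}{v}+t^2$. The coefficient of $t^{k+1}$ gives $\{G_k,\scal{\nabla\rho}{v}\}=0$, so $G_k$ is preserved by a flow which moves $x$ along the normals of $S$. If $k\ge1$, then $G_k$ vanishes over $S$, hence everywhere. Thus $k=0$, that is $\{G,\rho\}=0$.
\end{proof}

\section{Clifford billiards}
\label{sec:clifford}
After recalling Clifford systems in Section \ref{sec:systems}, we write down in Section \ref{sec:casimir} a quadratic integral shared by an infinite-dimensional family of tables. In Section \ref{sec:quartic} we find quartics with finite isometry groups in this family.

\subsection{Clifford systems}
\label{sec:systems}
A \emph{Clifford system} on $\R^N$ is a family of symmetric matrices $P_0,\dots,P_r$ with
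$$
P_iP_j+P_jP_i=2\delta_{ij}I .
$$
We use only the irreducible systems with
\begin{equation}\label{eq:dimensions}
r=8k,\qquad N=16^k,\qquad k\ge1,
\end{equation}
see \cite{FKM81,Rad14}. Here $P_1,\dots,P_r$ generate the Clifford algebra of dimension $2^r=N^2$, which is the algebra of all real $N\times N$ matrices, and $P_0=\pm P_1\cdots P_r$. It follows that the products of an even number of distinct matrices among $P_0,\dots,P_r$, with increasing indices, form a basis of the matrix algebra.

For $k=1$, one identifies $\R^{16}$ with the space of pairs of octonions and takes
$$
P_0(u,w)=(u,-w),\qquad P_i(u,w)=(e_iw,\bar e_iu),\quad 1\le i\le8,
$$
where $e_1,\dots,e_8$ is an orthonormal basis of the octonions.

For $x,v\in\R^N$, denote
\begin{equation}\label{eq:abc}
\begin{aligned}
a&=|x|^2, & b&=\scal{x}{v}, & c&=|v|^2,\\
a_i&=\scal{P_ix}{x}, & b_i&=\scal{P_ix}{v}, & c_i&=\scal{P_iv}{v},
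\end{aligned}
\qquad m_{ij}=\scal{P_iP_jx}{v}\quad(i\ne j).
\end{equation}
Note that $m_{ji}=-m_{ij}$. The common level sets of $a,a_0,\dots,a_r$ are the leaves of the \emph{Clifford foliation} \cite{Rad14}.

\begin{definition}
A table in $\R^N\times\R^l$, $l\ge0$, with coordinates $(x,z)$, is a \emph{Clifford table} if its boundary is a regular level set of a smooth function of the form $\psi(a,a_0,\dots,a_r,z)$.
\end{definition}

\subsection{The quadratic integral}
\label{sec:casimir}
In the next statement, $v$ is the $\R^N$-component of the velocity.

\begin{theorem}\label{th:casimir}
The function
\begin{equation}\label{eq:casimir}
C=\sum_{i<j}m_{ij}^2+\sum_{i=0}^r(a_ic_i-b_i^2)+(ac-b^2)
\end{equation}
is a nontrivial tangential integral of every Clifford table.
\end{theorem}

\begin{proof}
The matrices $P_iP_j$, $i\ne j$, are skew. So along the free motion $\dot m_{ij}=0$, $\dot a_i=2b_i$, $\dot b_i=c_i$, $\dot c_i=0$, and likewise for $a$, $b$, $c$. Hence each summand of $C$ is a Killing tensor.

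The $\R^N$-component of the normal to a Clifford table is a linear combination of $x,P_0x,\dots,P_rx$. It is therefore enough to check that $C$ is annihilated by the derivations $D=\scal{x}{\partial_v}$ and $D_p=\scal{P_px}{\partial_v}$. For $D$ this follows from
$$
Dm_{ij}=0,\qquad Db_i=a_i,\quad Dc_i=2b_i,\qquad Db=a,\quad Dc=2b .
$$
If $p$, $i$, $j$ are distinct, then $P_pP_iP_j$ is skew, and $D_pm_{ij}=0$. For $j\ne p$ we have
$$
D_pm_{pj}=a_j,\qquad D_pb_j=0,\qquad D_pc_j=-2m_{pj},
$$
and further
$$
D_pb_p=a,\qquad D_pc_p=2b,\qquad D_pb=a_p,\qquad D_pc=2b_p .
$$
Thus $D_p$ sends the three terms of (\ref{eq:casimir}) to
$$
2\sum_{j\ne p}a_jm_{pj},\qquad
-2\sum_{j\ne p}a_jm_{pj}+2a_pb-2ab_p,\qquad
2ab_p-2a_pb,
$$
whose sum is zero.

Finally, let $x$, $v$ be orthonormal vectors fixed by $P_0$. For $i\ge1$, the matrix $P_i$ exchanges the eigenspaces of $P_0$, so $a_i=b_i=c_i=0$ and $C(x,v)\ge2$. Since $C(0,v)=0$, the integral is nontrivial.
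\end{proof}

\begin{remark}
For $N=16$, the function $C$ is a constant multiple of $|x|^2|v'|^2$, where $v'$ is the projection of $v$ onto the fibre of the octonionic Hopf fibration through $x$. As an integral of the free motion it is known: see the vertical Laplacian of \cite{BB82} and the reduction by the third Hopf map in \cite{Yeg11}. A related phenomenon was found by Matveev and Nikolayevsky \cite{MN24}: some symmetric spaces carry quadratic Killing tensors which are not generated by Killing vector fields.
\end{remark}

\subsection{Quartic tables without continuous symmetries}
\label{sec:quartic}
Let $N=16$, $n=16+l$ and $u=(x,z)\in\R^n$. Fix positive numbers $\gamma_0,\dots,\gamma_8,\beta_1,\dots,\beta_l$ which are linearly independent over the rationals, and put
$$
q(u)=\sum_{i=0}^8\gamma_i\scal{P_ix}{x}^2+\sum_{j=1}^l\beta_jz_j^4 .
$$

\begin{theorem}\label{th:quartic}
For every $n\ge16$ and all sufficiently small $\varepsilon>0$, the domain
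$$
\Omega=\{u\in\R^n\mid |u|^2+\varepsilon q(u)<1\}
$$
is a table with a nontrivial quadratic integral. It is not an ellipsoid, and its isometry group is finite.
\end{theorem}

\begin{proof}
The domain lies in the unit ball, on which the Hessian of $|u|^2+\varepsilon q$ is positive definite for small $\varepsilon$. So $\Omega$ is a Clifford table, and Theorem \ref{th:casimir} applies.

An isometry $g$ of $\Omega$ fixes its centre of symmetry, so it is an orthogonal map. The radius $\rho$ of $\Omega$ in a unit direction $\theta$ satisfies $\rho^2+\varepsilon\rho^4q(\theta)=1$, and thus determines $q(\theta)$. Hence $g$ preserves $q$. Define an operator $T$ on symmetric $n\times n$ matrices by
$$
\tr\big(B\,\Hess q(u)\big)=4\scal{T(B)u}{u}.
$$
It commutes with conjugation by $g$. Extend $P_i$ by zero on $\R^l$, and let $Q_j$ be the orthogonal projection onto the $z_j$-axis. Then
$$
T(B)=\sum_i\gamma_i\big(\tr(P_iB)P_i+2P_iBP_i\big)+3\sum_j\beta_j\tr(Q_jB)Q_j .
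$$
The eigenvalues of $T$ are as follows:
\begin{itemize}
\item $18\gamma_p-2\sum_{i\ne p}\gamma_i$, on the matrix $P_p$;
\item $3\beta_j$, on the matrix $Q_j$;
\item numbers of the form $2\sum\pm\gamma_i$, on the symmetric $16\times16$ matrices orthogonal to all $P_i$, since conjugations by the $P_i$ are commuting involutions there;
\item $0$, on the orthogonal complement of all these.
\end{itemize}
By rational independence, the eigenvalues of the first two kinds are simple. So $gP_ig^{-1}=\pm P_i$ and $gQ_jg^{-1}=Q_j$. If all the signs are positive, then $g$ preserves $\R^{16}$ and commutes with every operator on it, so it acts as $\pm1$ on $\R^{16}$ and on each $z_j$-axis. The isometry group is therefore finite.

The maps $(x,z)\mapsto(P_ix,z)$ preserve $\Omega$ and act irreducibly on $\R^{16}$. If $\Omega$ were an ellipsoid, its section by $\R^{16}$ would thus be a ball. This is not so, because $q=\gamma_i$ on the unit vectors fixed by $P_i$.
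\end{proof}

\section{Light-like hypersurfaces and the structure of integrals}
\label{sec:converse}
We now turn to the converse. In Section \ref{sec:lifts} we separate the dependence of an integral on the energy, and attach a foliation to each way of doing so. In Section \ref{sec:lightlike} we show that, if this foliation has codimension at least two, the coefficients of the powers of the energy are conserved separately. The result is applied to integrals of any degree in Section \ref{sec:anydegree}. The case of codimension one is treated for quadratic integrals in Section \ref{sec:quadratic}.

\subsection{Lifts of a Killing tensor}
\label{sec:lifts}

\begin{definition}
A \emph{lift} of a Killing tensor $F$ over a connected open set $O\subset\R^n$ is a function $\hat F(x,v,E)$, real analytic in $x\in O$ and polynomial in $v$ and $E$, such that $\hat F(x,v,|v|^2)=F(x,v)$.
\end{definition}

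In Poisson brackets, $E$ is treated as a constant. Let $W_x$ be the span of the values at $x$ of the vector fields $\hat F_v(\cdot,v,E)$ and their iterated brackets. Points where $\dim W_x$ is maximal are called \emph{regular}, and the number $k=n-\dim W_x$ at such points is the \emph{corank} of the lift.

Near a regular point, $W$ is tangent to a foliation whose leaves are the common level sets of independent analytic functions $z_1,\dots,z_k$. A function $f(x)$ satisfies $\{\hat F,f\}=0$ if and only if it is a function of $z=(z_1,\dots,z_k)$.

\subsection{Motion along light-like generatrices}
\label{sec:lightlike}

\begin{proposition}\label{prop:key}
Let $x_0$ be a regular point of a lift $\hat F=\sum_jE^jG_j(x,v)$ of corank $k\ge2$. Suppose that a smooth hypersurface $U$ through $x_0$ satisfies $W_x\subset T_xU$ for all $x\in U$, and has definite second fundamental form at $x_0$. Then every $G_j$ is a Killing tensor.
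\end{proposition}

\begin{proof}
Since $\{F,H\}=0$, the bracket $\{\hat F,H\}$ vanishes for $E=H$. Hence
\begin{equation}\label{eq:mu}
\{\hat F,H\}=\mu\,(H-E),
\end{equation}
where $\mu$ is analytic in $x$ and polynomial in $v$, $E$. We need to prove that $\mu=0$, and it is enough to do so near $x_0$.

\emph{Step 1: the foliation is conformal.}
Let $f$ be a nonzero real linear combination of the $z_\alpha$. The canonical map $\tau_t(x,v)=(x,v+t\nabla f)$ preserves $\hat F$. Composing (\ref{eq:mu}) with it, we get
$$
\{\hat F,H\circ\tau_t\}=(\mu\circ\tau_t)(H\circ\tau_t-E),
\qquad
H\circ\tau_t=H+2t\scal{\nabla f}{v}+t^2|\nabla f|^2 .
$$
The bracket has degree at most two in $t$, and $H\circ\tau_t-E$ has degree exactly two. Therefore
\begin{equation}\label{eq:conformal}
\mu\circ\tau_t=\mu,\qquad
\{\hat F,\scal{\nabla f}{v}\}=\mu\scal{\nabla f}{v},\qquad
\{\hat F,|\nabla f|^2\}=\mu|\nabla f|^2 .
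\end{equation}
By polarization, the ratios $g^{\alpha\beta}=\scal{\nabla z_\alpha}{\nabla z_\beta}/|\nabla z_1|^2$ commute with $\hat F$, so they are functions of $z$. This holds for every choice of the analytic transverse coordinates $z$.

\emph{Step 2: a family of light-like hypersurfaces.}
Near $x_0$, the hypersurface $U$ is a union of leaves, so it has an equation $\rho(z)=0$ with $d\rho\ne0$. Taking the second order Taylor polynomial of $\rho$ as a new coordinate, we may assume that $\{z_1=0\}$ has second order contact with $U$ at $x_0$. Consider the Cauchy problem for a complex-valued function $h(z)$:
$$
\sum_{\alpha,\beta}g^{\alpha\beta}\frac{\partial h}{\partial z_\alpha}\frac{\partial h}{\partial z_\beta}=0,
\qquad h=iz_2\ \text{ for } z_1=0 .
$$
On $z_1=0$, the equation for $\partial h/\partial z_1$ has the simple root $\sqrt{g^{22}-(g^{12})^2}-ig^{12}$, whose real part is positive. The Cauchy--Kovalevskaya theorem gives an analytic solution with this root. Then $\re h$ is a defining function of $\{z_1=0\}$, so its Hessian is definite on $T_{x_0}U$.

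Extend all functions holomorphically to a neighbourhood of $x_0$ in $\C^n$, and put $w=\nabla h$, $A=\Hess h$. We have $w\ne0$ and $\scal{w}{w}=0$, so the level sets of $h$ are light-like. Differentiation gives $Aw=0$. Hence $A$ induces a symmetric operator $\bar A$ on the $(n-2)$-dimensional space $w^\perp/\C w$.

At $x_0$, this space is the complexification of the subspace of $T_{x_0}U$ orthogonal to the real and imaginary parts of $w$. The real part of the form defined by $A$ is definite there. It follows that $\bar A$ is invertible at $x_0$, and hence near $x_0$.

\emph{Step 3: an identity along the generatrices.}
Put $\ell=\scal{w}{v}$. Since $h$ is a function of $z$, relations (\ref{eq:conformal}) give $\{\hat F,\ell\}=\mu\ell$. In particular, the derivation $\{\hat F,\cdot\}$ is tangent to the hypersurface $Z=\{\ell=0\}$.

As $Aw=0$, the integral curves of $w$ are straight lines. The Hamiltonian flow of $\ell$ is the cotangent lift of the flow of $w$:
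$$
\Phi_s(x,v)=\big(x+sw(x),\ (I+sA(x))^{-1}v\big).
$$
For small $s$, denote
$$
H_s=H\circ\Phi_s,\qquad
M_s=\int_0^s\mu\circ\Phi_\sigma\,d\sigma,\qquad
J_s=\int_0^sH_\sigma\,d\sigma=s\scal{(I+sA)^{-1}v}{v}.
$$
From $\{\ell,\hat F\}=-\mu\ell$ we obtain $\hat F\circ\Phi_s=\hat F-M_s\ell$. So the composition of (\ref{eq:mu}) with $\Phi_s$ reads
$$
\{\hat F-M_s\ell,H_s\}=(H_s-E)\,\partial_sM_s .
$$
Since $\{\ell,H_s\}=\partial_sH_s$, on $Z$ this becomes $\{\hat F,H_s\}=\partial_s\big(M_s(H_s-E)\big)$. Integrating, we find
\begin{equation}\label{eq:main}
M_s\,(H_s-E)=\{\hat F,J_s\}\qquad\text{on } Z .
\end{equation}

\emph{Step 4: poles.}
On $Z$ we have $v\in w^\perp$, so $A$ may be replaced by $\bar A$ in the formula for $J_s$. As $\bar A$ is invertible, $J_s$ is a rational function of $s$ which is bounded at infinity. Near each point of a dense open subset of $Z$, it has a partial fraction expansion
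$$
J_s=\kappa_0+\sum_j\sum_{p=1}^{d_j}\frac{\kappa_{jp}}{(s-s_j)^p},
$$
where $\kappa_0$, $\kappa_{jp}$, $s_j$ are holomorphic functions on $Z$, the $s_j$ are distinct, and $\kappa_{jd_j}\ne0$. The sum over $j$ may be empty.

The derivation $\{\hat F,\cdot\}$, being tangent to $Z$, can be applied to this expansion. Thus $\{\hat F,J_s\}$ is bounded at infinity, and its only possible poles are the $s_j$, of order at most $d_j+1$. On the other hand, $H_s=\partial_sJ_s$ vanishes at infinity and has poles of order exactly $d_j+1$ at the $s_j$.

By (\ref{eq:main}), $M_s$ is the quotient of the polynomial $\{\hat F,J_s\}$ in $E$ by $H_s-E$. Long division expresses its coefficients polynomially through $H_s$ and the coefficients of $\{\hat F,J_s\}$. So $M_s$ is rational in $s$, with no finite poles other than the $s_j$. For $E\ne0$, equation (\ref{eq:main}) shows that it is also bounded at each $s_j$ and at infinity. Hence $M_s$ is constant in $s$, and $\mu=\partial_sM_s|_{s=0}=0$.

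By continuity, $\mu=0$ on all of $Z$ and for all $E$. For real $x$, the first relation in (\ref{eq:conformal}) says that $\mu$ does not change when a multiple of $\nabla\re h$ is added to $v$. Such a translation brings any $v$ into $Z$, because $\scal{w}{\nabla\re h}\ne0$. Thus $\mu=0$.
\end{proof}

\begin{remark}
The assumption on the second fundamental form cannot be omitted. The integral $|x|^2|v|^2-\scal{x}{v}^2$ of the billiard within a cone \cite{MY25} has the lift $|x|^2E-\scal{x}{v}^2$, of corank $n-1$, whose coefficients are not Killing tensors.
\end{remark}

\subsection{Integrals of arbitrary degree}
\label{sec:anydegree}
A \emph{Nash function} is a real analytic function which is algebraic over $\R(x_1,\dots,x_n)$. For the standard facts on Nash functions and semialgebraic sets used below, see \cite{BCR98}.

\begin{definition}
A table has \emph{transcendental normal} if there is no piece of $S$ on which $\nu$ is the restriction of a Nash vector field defined on an open subset of $\R^n$.
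\end{definition}

For such a table, no piece of $S$ lies in an algebraic hypersurface, and hence none lies in a nowhere dense semialgebraic set. Indeed, if $P$ were a nonzero polynomial of least degree vanishing on a piece, then $\nu=\pm\nabla P/|\nabla P|$ on a smaller piece.

Integral hypersurfaces of an analytic field of hyperplanes are analytic. So every nowhere analytic table has transcendental normal. An analytic example is given in Section \ref{sec:all}.

Let $f$ be a polynomial on $\R^n$. We call a nonzero subspace $V$ a \emph{mirror space} of $f$ if it is maximal among the subspaces for which $f$ is invariant under the group $O(V)$, acting trivially on $V^\perp$. If the reflection $\sigma_e$ in the hyperplane $e^\perp$ preserves $f$, then $e$ lies in a mirror space.

\begin{lemma}\label{lemma:mirror}
A polynomial has finitely many mirror spaces.
\end{lemma}

\begin{proof}
Let $K\subset O(n)$ be the stabilizer of $f$, which is a closed subgroup. If $V\cap V'\ne0$, then $O(V)$ and $O(V')$ generate $O(V+V')$. So distinct mirror spaces intersect trivially.

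Suppose that unit vectors $e_j$ from distinct mirror spaces converge to $e$. Then $\sigma_e\in K$, so $e$ lies in a mirror space $V$, and we may assume that $e_j\notin V$. The maps $\sigma_{e_j}\sigma_e\in K$ rotate planes containing $e$ through nonzero angles tending to zero. Hence $K$ contains all rotations of a limit plane, and $\dim V\ge2$. The mirror space $\sigma_{e_j}V$ contains $V\cap e_j^\perp\ne0$, so it equals $V$. Since $e_j\notin V$, this forces $e_j\perp V$, which contradicts $e_j\to e$.
\end{proof}

\begin{theorem}\label{th:structure}
For a table with transcendental normal, every polynomial integral has the form
$$
F=\sum_j|v|^{2j}G_j,
$$
where the $G_j$ are tangential integrals. If $F$ is homogeneous of degree $m$, then $G_j$ is homogeneous of degree $m-2j$.
\end{theorem}

\begin{proof}
We may assume that $F$ is homogeneous of degree $m$. For $x\in S$, it is even in the normal component of $v$. So it can be written uniquely as
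\begin{equation}\label{eq:boundary}
F(x,v)=\sum_j|v|^{2j}g_j(x,v),\qquad x\in S,
\end{equation}
where $g_j$ is a form of degree $m-2j$ in the tangential component of $v$, depending smoothly on $x$. We first show that each piece $U$ contains a smaller piece over which all the $g_j$ are restrictions of Killing tensors.

The pairs $(x,V)$, where $V$ is a mirror space of $F(x,\cdot)$, form a semialgebraic set. By Lemma \ref{lemma:mirror}, it has finite fibres over $\R^n$. Outside a nowhere dense closed semialgebraic subset of $\R^n$, it is therefore locally a finite union of graphs of Nash maps. For $x\in U$, the vector $\nu(x)$ lies in a mirror space. After shrinking $U$, we may assume that $\nu(x)\in V(x)$ on $U$ for one of these maps $V$, defined on a ball containing $U$.

Let $p$ be the projection of $v$ onto $V(x)^\perp$. By $O(V(x))$-invariance, $F(x,v)$ is a polynomial in $p$ and $|v-p|^2$. Replacing $|v-p|^2$ by $E-|p|^2$, we obtain a lift $\hat F$ with Nash coefficients, which equals $\sum_jE^jg_j$ over $U$. The fields $\hat F_v$ are orthogonal to $V$, so they and their brackets are tangent to $U$.

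The points which are not regular for $\hat F$ lie in the zero set of a nonzero Nash function. Hence $U$ contains a regular point, and the corank is at least one. It cannot equal one, since the unit normal to $W$ would then be a Nash field extending $\nu$. Proposition \ref{prop:key} now proves the claim.

For $y\in\Omega$ and $v\ne0$, let $x$ be the point where the ray $y+tv$, $t>0$, meets $S$, and put $G_j(y,v)=g_j(x,v)$. This is a smooth function on a connected set, constant along the free motion. By the claim and Lemma \ref{lemma:killing}, its derivatives of order $2m+1$ vanish on a dense set, hence everywhere. So $G_j$ is a polynomial and a Killing tensor. Over $S$ it agrees with $g_j$ for outward vectors $v$, hence for all $v$, so it is tangential. Finally, (\ref{eq:boundary}) extends along the rays to the required identity.
\end{proof}

\subsection{Quadratic integrals}
\label{sec:quadratic}
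Write a homogeneous quadratic Killing tensor as $F=\scal{K(x)v}{v}$, with $K(x)$ symmetric. It is invariant under reflection in a hypersurface if and only if the normal is an eigenvector of $K$ at each point of that hypersurface.

We need the local form of Berger's theorem on caustics \cite{Ber95}, as stated in \cite[Section 1.3]{Glu20}.

\begin{theorem}[Berger]\label{th:berger}
Let $S$ and $U$ be germs of $C^2$ hypersurfaces in $\R^n$, $n\ge3$, at distinct points $x$ and $y$, with nondegenerate second fundamental forms. Let the line $yx$ be tangent to $U$ at $y$ and transversal to $S$ at $x$, and let its reflection in $S$ be tangent to a germ of a $C^2$ hypersurface $U'$ at a point $y'\ne x$. If all nearby lines tangent to $U$ are reflected into lines tangent to $U'$, then $S$ is contained in a quadric.
\end{theorem}

The passage from commuting reflections to Berger's theorem in the next lemma follows the strategy of Glutsyuk \cite{Glu20}, who treated nested convex billiards.

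\begin{lemma}\label{lemma:two}
Let $S_1$, $S_2$ be germs at $x_0$ of analytic hypersurfaces in $\R^n$, $n\ge3$, with nondegenerate second fundamental forms. Suppose that their normals satisfy $K\nu_i=\lambda_i\nu_i$ on $S_i$, for a quadratic Killing tensor $K$, and that $\lambda_1(x_0)\ne\lambda_2(x_0)$. Then $S_1$ is contained in a quadric.
\end{lemma}

\begin{proof}
The hypersurfaces are orthogonal along their intersection. Let $\sigma_i$ be the reflection in $S_i$, acting on oriented lines which meet $S_i$ transversally. These maps are symplectic \cite{Tab05} and preserve the function defined by $F$ on the space of lines. So they commute with its Hamiltonian flow.

Take a line through $x_0$ transversal to both hypersurfaces. A nearby line $x+sv$, $|v|=1$, meets $S_i$ at a parameter $s=s_i$. The equation $s_1=s_2$ describes the lines meeting $S_1\cap S_2$, and on them $\sigma_1\sigma_2=\sigma_2\sigma_1$ by orthogonality. The flow of $F$ has $\dot x=2Kv$. At $x=x_0$ we thus get $\scal{2Kv+\dot s_iv}{\nu_i}=0$, that is $\dot s_i=-2\lambda_i$. So the flow is transversal to $\{s_1=s_2\}$, and
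\begin{equation}\label{eq:commute}
\sigma_1\sigma_2=\sigma_2\sigma_1
\end{equation}
in a whole neighbourhood of the chosen line.

Now take a line $L_0$ tangent to $S_2$ at $x_0$, and neither tangent nor normal to $S_1$. The line $L_0'=\sigma_1L_0$ is also tangent to $S_2$ at $x_0$. For a generic choice, neither of them has an asymptotic direction. A complex line near $L_0$ meets the complexification of $S_2$ in two points near $x_0$. Their discriminant $\delta$ has nonzero differential, and it vanishes exactly on the tangent lines. Define $\delta'$ near $L_0'$ in the same way. We claim that $\delta$ and $\delta'\circ\sigma_1$ have the same germ of zeros at $L_0$.

Suppose not. Then neither of them, nor their product, is a square, so the germ
$$
Y=\{(L,t,t')\mid t^2=\delta(L),\ t'^2=\delta'(\sigma_1L)\}
$$
is irreducible. A point of $Y$ is a line $L$ with a choice of points $y\in L\cap S_2$ and $y'\in\sigma_1L\cap S_2$. Let $R_y$ be the reflection in the tangent hyperplane of $S_2$ at $y$. Both sides of the equation
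$$
\sigma_1(R_yL)=R_{y'}(\sigma_1L)
$$
are holomorphic on $Y$. By (\ref{eq:commute}), it holds near the points with $y=y'=x_0$ and $L$ real and transversal to $S_2$. Such points accumulate at the base point of $Y$, so the equation holds on $Y$. Its left-hand side does not depend on $y'$. Thus a generic line near $L_0'$ has the same reflection at both of its points on $S_2$. The reflected line contains both points, so it coincides with the original one. This is impossible for a line which is neither tangent nor normal to $S_2$, and the claim follows.

Take a real line near $L_0$ which is tangent to $S_2$ at a point outside $S_1$. It meets $S_1$ at a point outside $S_2$. By the claim, Theorem \ref{th:berger} applies there, with $U$ and $U'$ being germs of $S_2$. The lemma follows by analyticity.
\end{proof}

\begin{theorem}\label{th:quadratic}
Let the boundary $S$ of a table be real analytic and not contained in an algebraic hypersurface. Then every homogeneous quadratic integral is the sum of a tangential integral and a constant multiple of $|v|^2$.
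\end{theorem}

\begin{proof}
We have $K\nu=\lambda\nu$ on $S$, and we need to show that the analytic function $\lambda$ is constant. By analyticity, no piece of $S$ lies in an algebraic hypersurface. Hence there is a ball meeting $S$ on which the distinct eigenvalues of $K$ are Nash functions of constant multiplicity, and one of them, $\lambda_1$, equals $\lambda$ on a piece $U$. Each eigenvalue $\lambda_i$ gives a lift
$$
\hat F_i=\scal{(K-\lambda_iI)v}{v}+\lambda_iE,
$$
with distribution $W_i$. The distribution $W_1$ is tangent to $U$, and $U$ contains regular points. If the corank of $\hat F_1$ is at least two, then $\lambda_1$ is constant by Proposition \ref{prop:key}. So we assume that it equals one.

Suppose first that $\lambda_1$ is not a rational function. Its minimal polynomial over $\R(x)$ divides the characteristic polynomial of $K$, so it has another root $\lambda_2$ among the eigenvalues. The isomorphism $\R(x,\lambda_1)\to\R(x,\lambda_2)$ commutes with partial derivatives, and takes the fields spanning $W_1$ to those spanning $W_2$. Hence $\hat F_2$ has corank one too. Choose a nonzero field $N_1$ orthogonal to $W_1$, with components in $\R(x,\lambda_1)$, and let $N_2$ be its image. At a regular point where $N_i\ne0$, the determinant
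$$
\Delta_i=\det\begin{pmatrix}\partial N_i/\partial x & N_i\\ N_i^T & 0\end{pmatrix}
$$
is nonzero exactly when the leaf of $W_i$ has nondegenerate second fundamental form. Since $S$ is locally a leaf of $W_1$, we have $\Delta_1\not\equiv0$, and therefore $\Delta_2\not\equiv0$. Choose $x_0\in U$ regular for $\hat F_2$, with $\Delta_2(x_0)\ne0$. The normal of the leaf of $W_2$ through $x_0$ is orthogonal to the image of $K-\lambda_2I$, so it is an eigenvector with eigenvalue $\lambda_2$. By Lemma \ref{lemma:two}, a piece of $S$ lies in a quadric, which is a contradiction.

Thus $\lambda_1$ is rational. Being a root of a monic polynomial over $\R[x]$, it is a polynomial, and it is an eigenvalue of $K$ on all of $\R^n$. Its degree is at most two, since $|\lambda_1|\le\|K\|$. On $U$, the formula for the derivative of an eigenvalue and the equation $\{F,H\}=0$ give
$$
\partial_\nu\lambda_1=\scal{(\partial_\nu K)\nu}{\nu}=0 .
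$$
By analyticity, the affine vector field $\nabla\lambda_1$ is tangent to all of $S$, so its flow preserves the bounded domain $\Omega$. Its linear part is symmetric, and boundedness excludes nonzero real eigenvalues. So the field is constant, and hence zero.
\end{proof}

Together with Proposition \ref{prop:foliation}, Theorems \ref{th:structure} and \ref{th:quadratic} give the following.

\begin{corollary}
Suppose that a table has transcendental normal and a nontrivial polynomial integral, or that it is analytic, not algebraic, and has a nontrivial integral of degree at most two. Then a dense open subset of its boundary is a union of leaves of a Riemannian foliation of positive dimension, defined outside a proper algebraic subset of $\R^n$.
\end{corollary}

\begin{remark}
Some exception for algebraic tables is necessary in Theorems \ref{th:structure} and \ref{th:quadratic}. The ellipsoid $\scal{B^{-1}x}{x}=1$ has the integral $\scal{Bv}{v}+|x|^2|v|^2-\scal{x}{v}^2$, for which $\lambda=|x|^2$. We do not prove that ellipsoids are the only exceptions.
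\end{remark}

\section{The algebra of integrals of a Clifford billiard}
\label{sec:algebra}
Throughout this section $l=0$, so that $n=N=16^k$ and $r=2\log_2n$, as in (\ref{eq:dimensions}). Section \ref{sec:many} gives a lower bound for the number of independent integrals of any Clifford table. In Section \ref{sec:all} we use Theorem \ref{th:structure} to find all integrals of one such table, and then estimate their degrees.

\subsection{The number of independent integrals}
\label{sec:many}
Let $\mathfrak g$ be the linear span of the functions (\ref{eq:abc}). Its dimension is at most $(r+3)(r+4)/2$. It consists of the functions
$$
\scal{Ax}{x}+\scal{Lx}{v}+\scal{Bv}{v},\qquad A,B\in\mathcal J,\quad L\in\mathcal L,
$$
where $\mathcal J$ is spanned by $I,P_0,\dots,P_r$, and $\mathcal L$ by the products of two elements of $\mathcal J$. The Clifford relations imply that $\mathcal L$ is closed under commutators and transposition, and that $L^TA+AL\in\mathcal J$. Moreover,
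\begin{equation}\label{eq:bracket}
\{\scal{Av}{v},\scal{Bx}{x}\}=4\scal{ABx}{v}.
\end{equation}
Hence $\mathfrak g$ is a Lie algebra under the Poisson bracket.

The functions $a,a_i,c,c_i$ are eigenvectors of $\{b,\cdot\}$ with nonzero eigenvalues, so (\ref{eq:bracket}) shows that $\{\mathfrak g,\mathfrak g\}=\mathfrak g$. Since $\{c,a_i\}=4b_i$ and $\{c,b_i\}=2c_i$, it also shows that $\mathfrak g$ is generated by $c,a,a_0,\dots,a_r$.

\begin{remark}
This is the Tits--Kantor--Koecher construction for the Jordan algebra $\mathcal J$. The connection of Jordan algebras with Clifford foliations is due to Mendes and Radeschi \cite{MR20}.
\end{remark}

Denote by $\mathcal I$ the algebra of real polynomials in $(x,v)$ which commute with $\mathfrak g$. It is graded by the degree in $v$, and it contains the integral (\ref{eq:casimir}).

\begin{theorem}\label{th:many}
The elements of $\mathcal I$ are tangential integrals of every Clifford table in $\R^n$, $n=16^k$. Each such table has at least
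$$
2n+1-(\log_2n+2)(2\log_2n+3)
$$
functionally independent polynomial integrals.
\end{theorem}

\begin{proof}
An element of $\mathcal I$ commutes with $c=H$, so it is a Killing tensor. It commutes with $a,a_0,\dots,a_r$, so it is tangential.

The Hamiltonian fields of $\mathfrak g$ form a perfect Lie algebra of linear vector fields. Its complexification is therefore the Lie algebra of a connected algebraic subgroup of $GL(2n,\C)$ with no nontrivial characters. For such a group, every rational invariant is a quotient of polynomial invariants. By Rosenlicht's theorem, the field of rational invariants has transcendence degree equal to the codimension of a generic orbit; see \cite{PV94} for these facts. The invariants are defined over $\R$, so $\mathcal I$ has transcendence degree at least $2n-\dim\mathfrak g$.

Elements of $\mathcal I$ are constant along the lines $(x,v+tx)$, while $H$ is not. So $H$ is transcendental over $\mathcal I$ and adds one more integral. Algebraically independent polynomials are functionally independent.
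\end{proof}

\subsection{Integrals of high degree}
\label{sec:all}
For $k\ge2$ and small $\varepsilon>0$, consider the domain
\begin{equation}\label{eq:table}
\Omega_k=\Big\{x\in\R^n\ \Big|\ |x|^2+\varepsilon\sum_{i=0}^r\exp\big(\exp\scal{P_ix}{x}\big)<1\Big\}.
\end{equation}
As in Theorem \ref{th:quartic}, it is a Clifford table, and its boundary $S$ is analytic.

\begin{theorem}\label{th:all}
The table $\Omega_k$ has transcendental normal and a finite isometry group. Its tangential integrals are exactly the elements of $\mathcal I$, and its algebra of polynomial integrals is $\mathcal I[H]$.
\end{theorem}

\begin{proof}
The Gram determinant of $x,P_0x,\dots,P_rx$ equals $a^r(a^2-\sum a_i^2)$. Since $n/2>r$, there are unit vectors $x_\pm$ with $P_0x_\pm=\pm x_\pm$ and $x_-\perp P_ix_+$ for all $i\ge1$. All the $a_i$ vanish at $x_++x_-$. Hence the map $\pi=(a,a_0,\dots,a_r)$ is a submersion on a dense open cone.

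The normal to $S$ is proportional to $x+\sum t_iP_ix$, where $t_i=\varepsilon e^{a_i}\exp(e^{a_i})$. We claim that $x_1,\dots,x_n,t_0,\dots,t_r$ are algebraically independent as functions on $S$.

Near a point of $S$ where $\pi$ is a submersion, the functions $a_0,\dots,a_r$ can be completed to local coordinates on $S$ by $n-r-2$ linear functions $y_j$ of $x$. On $S$ we have $a=1-\sum t_ie^{-a_i}$. The functions $s$, $e^s$, $\exp(e^s)$ of one variable are algebraically independent, by their growth. It follows that the $n+r+1$ functions $a$, $a_i$, $t_i$, $y_j$ are algebraically independent on $S$. They are polynomials in the $n+r+1$ functions $x_j$, $t_i$, which proves the claim. By analyticity, it holds on every piece of $S$.

The $t_i$ are rational functions of $x$ and $\nu$, so the claim shows that the normal is transcendental. Let $G$ be a tangential integral. For each $v$, the polynomial $\scal{G_v(x,v)}{x+\sum t_iP_ix}$ in $(x,t)$ vanishes on $S$, hence identically. So $G$ commutes with $a,a_0,\dots,a_r$, as well as with $c$, and $G\in\mathcal I$. Theorems \ref{th:structure} and \ref{th:many} now describe all polynomial integrals.

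Finally, let $\xi$ be a Killing field tangent to $S$. Then $\scal{\xi}{v}\in\mathcal I$, so $\scal{\xi(x)}{Ax}=0$ for all $x$ and all $A\in\mathcal J$. Hence $\xi(x)=Lx$, where $L$ is skew and commutes with every $P_i$. Such a matrix is scalar, so $L=0$.
\end{proof}

For ellipsoids and for symmetric tables, the classical integrals are generated in degree at most two. No such bound holds for convex tables in general.

\begin{theorem}\label{th:degree}
For every $m$ and all sufficiently large $k$, the table $\Omega_k$ has a polynomial integral which is functionally independent of all its polynomial integrals of degree at most $m$.
\end{theorem}

\begin{proof}
Let $\mathcal I_j$ be the component of $\mathcal I$ of degree $j$ in $v$. Its elements commute with $b$, so they have degree $j$ in $x$ too. They are invariant under the Lie algebra $\mathfrak{so}(r+1)$ spanned by the products $P_pP_q$, $p\ne q$. So $\mathcal I_j$ embeds into the space of invariants of $(\R^n\otimes\R^n)^{\otimes j}$.

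The basis of even products from Section \ref{sec:systems} identifies $\R^n\otimes\R^n$ with $\Lambda^{\mathrm{even}}\R^{r+1}$ as a representation. The element $-I\in O(r+1)$ acts trivially on this space and has determinant $-1$. Hence $\mathcal I_j$ embeds into the space of $O(r+1)$-invariants of the exterior algebra $\Lambda(\R^{r+1}\otimes\R^j)$.

By the first fundamental theorem for the orthogonal group \cite{Wey46}, invariant tensors are spanned by complete pairings. So these invariants are polynomials in the commuting elements
$$
\omega_{st}=\sum_{i=0}^re_i^{(s)}\wedge e_i^{(t)},\qquad 1\le s<t\le j,
$$
where $e_0^{(s)},\dots,e_r^{(s)}$ is the standard basis of the $s$-th copy of $\R^{r+1}$. As $\omega_{st}^{r+2}=0$, we obtain
\begin{equation}\label{eq:bound}
\dim\mathcal I_j\le(r+2)^{j(j-1)/2}.
\end{equation}

By Theorems \ref{th:structure} and \ref{th:all}, integrals of degree at most $m$ are polynomials in $H$ and elements of $\mathcal I_1,\dots,\mathcal I_m$. Thus at most $1+m(r+2)^{m(m-1)/2}$ of them are independent. This number is polynomial in $r$, while the lower bound of Theorem \ref{th:many} grows like $2^{r/2+1}$.
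\end{proof}

\begin{example}
Take $k=2$, so that $n=256$ and $r=16$. By Theorem \ref{th:many}, the table (\ref{eq:table}) has at least $323$ independent polynomial integrals, out of the $511$ independent integrals of the free motion. It has no linear integral, and by (\ref{eq:bound}) at most $19$ independent integrals of degree two, including the energy. So integrals of degree at least three are already needed in this dimension. For $k=3$, the table has at least $7815$ independent polynomial integrals out of $8191$.
\end{example}

\begin{thebibliography}{FKM81}

\bibitem[BB82]{BB82}
L.~B\'erard-Bergery and J.-P.~Bourguignon, \emph{Laplacians and Riemannian submersions with totally geodesic fibres}, Illinois J. Math. \textbf{26} (1982), 181--200.

\bibitem[Ber95]{Ber95}
M.~Berger, \emph{Seules les quadriques admettent des caustiques}, Bull. Soc. Math. France \textbf{123} (1995), 107--116.

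\bibitem[BM17]{BM17}
M.~Bialy and A.~E.~Mironov, \emph{Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. \textbf{313} (2017), 102--126.

\bibitem[BM18]{BM18}
M.~Bialy and A.~E.~Mironov, \emph{A survey on polynomial in momenta integrals for billiard problems}, Philos. Trans. Roy. Soc. A \textbf{376} (2018), 20170418.

\bibitem[BCR98]{BCR98}
J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem[Bol90]{Bol90}
S.~V.~Bolotin, \emph{Integrable Birkhoff billiards}, Vestnik Moskov. Univ. Ser. I Mat. Mekh. (1990), no.~2, 33--36.

\bibitem[DM22]{DM22}
V.~Dragovi\'c and A.~E.~Mironov, \emph{On differential equations of integrable billiard tables}, arXiv:2207.09585.

\bibitem[FKM81]{FKM81}
D.~Ferus, H.~Karcher, and H.-F.~M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. \textbf{177} (1981), 479--502.

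\bibitem[Glu20]{Glu20}
A.~Glutsyuk, \emph{On commuting billiards in higher-dimensional spaces of constant curvature}, Pacific J. Math. \textbf{305} (2020); arXiv:1807.10567.

\bibitem[Glu21]{Glu21}
A.~Glutsyuk, \emph{On polynomially integrable Birkhoff billiards on surfaces of constant curvature}, J. Eur. Math. Soc. \textbf{23} (2021); arXiv:1706.04030.

\bibitem[MN24]{MN24}
V.~S.~Matveev and Y.~Nikolayevsky, \emph{Quadratic Killing tensors on symmetric spaces which are not generated by Killing vector fields}, arXiv:2312.16518.

\bibitem[MR20]{MR20}
R.~Mendes and M.~Radeschi, \emph{Singular Riemannian foliations and their quadratic basic polynomials}, Transform. Groups \textbf{25} (2020); arXiv:1611.02067.

\bibitem[MY25]{MY25}
A.~E.~Mironov and S.~Yin, \emph{Integrable Birkhoff billiards inside cones}, arXiv:2501.12843.

\bibitem[MY26]{MY26}
A.~E.~Mironov and S.~Yin, \emph{Integrability of billiards inside cones as a discrete-time Hamiltonian system}, arXiv:2603.28347.

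\bibitem[MV91]{MV91}
J.~Moser and A.~P.~Veselov, \emph{Discrete versions of some classical integrable systems and factorization of matrix polynomials}, Comm. Math. Phys. \textbf{139} (1991), 217--243.

\bibitem[Ope26]{Ope26}
OpenAI, \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprint (2026), github.com/openai/math.

\bibitem[PV94]{PV94}
V.~L.~Popov and E.~B.~Vinberg, \emph{Invariant theory}, Algebraic geometry IV, Encyclopaedia Math. Sci., vol.~55, Springer, Berlin, 1994.

\bibitem[Rad14]{Rad14}
M.~Radeschi, \emph{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

\bibitem[Tab05]{Tab05}
S.~Tabachnikov, \emph{Geometry and billiards}, Amer. Math. Soc., Providence, RI, 2005.

\bibitem[Wey46]{Wey46}
H.~Weyl, \emph{The classical groups}, 2nd ed., Princeton University Press, Princeton, NJ, 1946.

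\bibitem[Yeg11]{Yeg11}
V.~Yeghikyan, \emph{Reductions related with Hopf maps}, arXiv:1101.4299.

\end{thebibliography}

\end{document}
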